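\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}
\newcommand{\sC}{\mathscr C}\newcommand{\sD}{\mathscr D}\newcommand{\sL}{\mathscr L}
\newcommand{\fa}{\mathfrak a}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
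\newcommand{\fm}{\mathfrak m}\newcommand{\fE}{\mathfrak E}\newcommand{\fV}{\mathfrak V}
\newcommand{\bo}{\mathbf 1}\newcommand{\vep}{\varepsilon}
\newcommand{\g}{\gamma}\newcommand{\gk}{\kappa}
\DeclareMathOperator{\PSL}{PSL}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Per}{Per}

\begin{document}

\title[Low-Lying Geodesics in the Class Group]
{Low-Lying Fundamental Geodesics Equidistribute in the Class Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ideal class of a real quadratic field is low-lying if its closed geodesic stays in a fixed compact part of the modular surface. For a large compact part, we prove that the low-lying classes equidistribute in the class group, with a power saving. In particular they meet every coset of every subgroup of small index, and every class is a product of three of them. This holds for all but $O(T^{1/3+\eta})$ of the discriminants $t^2-4\le T$, and for almost all discriminants $D$ with fundamental unit below $D^{3/4-\eta}$.
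\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Bourgain and Kontorovich \cite{BK17} proved that a compact part of the modular surface contains infinitely many fundamental geodesics. We determine how such geodesics are distributed in their class groups, for almost every discriminant with a small unit. The main task is to count low-lying geodesics on congruence covers, uniformly in the level.

\subsection{Statement of the Main Theorem}\

Let $D>0$ be a non-square discriminant. Write $\sC_D$ for the wide class group of the quadratic order $\cO_D$, and $h_D=|\sC_D|$. Let $\epsilon_D=(t+u\sqrt D)/2$ come from the least positive solution of $t^2-Du^2=4$. Each class $\g\in\sC_D$ determines a closed geodesic in
$$
\cX=\PSL_2(\Z)\backslash\PSL_2(\R),
$$
up to a reflection which preserves height. Let $\cY_A\subset\cX$ be the compact set lying over the part $\Im z\le A$ of the standard fundamental domain. The {\bf low-lying} classes are the elements of
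$$
\sL_A(D):=\{\g\in\sC_D:\g\subset\cY_A\}.
$$
Equivalently, all integral ideals in $\g$ have norm at least $\sqrt D/(2A)$, so that Minkowski's bound is sharp for $\g$ up to a constant.

By Duke's theorem \cite{Duk88}, these classes are a vanishing proportion of $\sC_D$. Einsiedler, Lindenstrauss, Michel and Venkatesh (see \cite[\S1.5]{ELMV09}) asked whether, for some $A$, they occur for infinitely many fundamental $D$. The answer is yes.

\begin{thm}[\cite{BK17}]\label{thm:BK}
For each $\eta>0$ there is an $A$ such that, for large $T$, more than $T^{1/2-\eta}$ fundamental discriminants $D\le T$ satisfy $|\sL_A(D)|>h_D^{1-\eta}$.
\end{thm}

The discriminants found there have the form $t^2-4$, and may have density zero among these. The local-global conjecture of \cite{BK18} predicts that every large $t$ is the trace of a low-lying geodesic. That paper proves an exponent of distribution $1/3-\eta$ for the traces; see also \cite{Kon22}. Versions of Theorem \ref{thm:BK} are known for reciprocal geodesics \cite{BK19} and for the Picard manifold \cite{McK19}. The parallel problem for rationals is Zaremba's conjecture, whose solution is announced in \cite{Shk26,Zha26}. Mercat's construction \cite{Mer13} turns it into low-lying geodesics over any given field, but in general not fundamental ones.

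The results just quoted do not locate $\sL_A(D)$ inside the group $\sC_D$. Duke's theorem persists for cosets of subgroups of index up to a small power of $D$ \cite{Pop06,HM06}. We show that Theorem \ref{thm:BK} does too, and we enlarge its set of discriminants.

\begin{thm}\label{thm:main}
For each $\eta>0$ there are $A<\infty$, $c>0$, and a set $\sD$ of positive fundamental discriminants with the following properties.
\begin{enumerate}
\item Let $D\in\sD$. Every coset $\g H$ of every subgroup $H\le\sC_D$ of index at most $D^c$ satisfies
$$
|\g H\cap\sL_A(D)|>|H|^{1-\eta}.
$$
Moreover, every class in $\sC_D$ is a product of three classes in $\sL_A(D)$.
\item The set $\sD$ contains all but $O(T^{1/3+\eta})$ of the fundamental discriminants $t^2-4\le T$. It also contains all but $O(T^{1/2-c})$ of the fundamental $D\le T$ with $\epsilon_D\le D^{3/4-\eta}$, and
\begin{equation}\label{eq:log2}
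\#(\sD\cap[1,T])\gg T^{1/2}(\log T)^2\qquad(T\to\infty).
\end{equation}
\end{enumerate}
\end{thm}

The order in \eqref{eq:log2} is that of all discriminants with units in this range, cf.\ \cite{Hoo84}.

Theorem \ref{thm:main} comes from an asymptotic formula. With $\mu$ the Haar probability measure, define the escape rate
$$
\gk_A:=-\limsup_{s\to\infty}\frac1s\log\mu\{x:\text{the geodesic from $x$ stays in $\cY_A$ for time $s$}\}.
$$
It tends to $0$ as $A\to\infty$. The geodesics of discriminant $D$ have length $2\log\epsilon_D$, so one expects $\sL_A(D)$ to have density $\epsilon_D^{-2\gk_A}$. Set
$$
\cE_A(D):=\max_{\chi\in\widehat{\sC_D}}\bigg|\frac{\epsilon_D^{2\gk_A}}{h_D}\sum_{\g\in\sL_A(D)}\chi(\g)-\bo_{\{\chi=1\}}\bigg|.
$$

\begin{thm}\label{thm:char}
Let $0<\eta\le1/4$, and let $A$ be sufficiently large in terms of $\eta$. Then for $0\le\beta<1/32$,
\begin{equation}\label{eq:char1}
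\#\{D=t^2-4\le T:\cE_A(D)>D^{-\beta}\}\ll T^{1/3+16\beta/3+\eta}.
\end{equation}
Moreover,
\begin{equation}\label{eq:char2}
\#\{D\le T:\epsilon_D\le D^{3/4-\eta},\ \cE_A(D)>D^{-\eta/200}\}\ll T^{1/2-\eta/200}.
\end{equation}
\end{thm}

Here $D$ need not be fundamental. So already the trivial character shows that, for large $A$, all but $O(N^{2/3+\eta})$ integers $t\le N$ are traces of closed geodesics with partial quotients at most $2A$.

One would like to have every large $D=t^2-4$ in Theorem \ref{thm:char}. We do not prove this; Step 3 below shows where the method stops. Our $A$ is very large, and the implied constants are ineffective because we use Siegel's theorem.

\subsection{Ingredients}\

This subsection is only an outline. Take $D=t^2-4$ with $t\asymp N$, and let $F=\epsilon_D^{2\gk_A}\bo_{\sL_A(D)}$.

\subsubsection{Step 1: Translate by Small Ideals}\

Multiplication by a prime ideal $\fp$ permutes $\sC_D$. By Cauchy-Schwarz, all Fourier coefficients of $F-1$ are therefore controlled by the correlations of $F(\fp\g)$ with $F(\fp'\g)$. This device belongs to Linnik's ergodic method \cite{Lin68} and to amplification \cite{DFI93}; we use it in the form given by Venkatesh \cite{Ven10}. After summing over $t$, a correlation counts the closed geodesics on $\Gamma_0(pp')\backslash\PSL_2(\R)$ whose images under two maps to $\cX$ are both low-lying. The trace no longer has to be detected. We take this step twice: small primes remove the character, and larger ones bound the exceptional set.

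\subsubsection{Step 2: Count on Congruence Covers}\

We replace the geodesic flow by a random walk whose paths shadow geodesics. Whether an excursion of the shadowed geodesic leaves $\cY_A$ can be read from a stretch of the path, and we prove that such stretches contribute operators of nearly tempered size. This gives an operator renewal equation, as in \cite{Sar02}. It needs only the spectral theory of congruence groups, and no expansion for thin semigroups. At level $n$, the relative error is about $n/N+N^{-1/2}$.

\subsubsection{Step 3: Decouple by Hecke Operators}\

In the main term, the two conditions are independent up to $n^{-1/2}$, on average over $n=pp'$. The errors $n^{-1/2}$ and $n/N$ balance at $n=N^{2/3}$. This leaves $N^{2/3}$ exceptional traces, which is the $T^{1/3}$ in \eqref{eq:char1}.

\subsection{Organization}\

Standard facts are gathered in \S\ref{sec:prelim}. In \S\ref{sec:setup} we construct the walk, state the counting theorem, and cut paths into blocks. Sections \ref{sec:main} and \ref{sec:err} treat the main and error terms. The counting theorem is proved in \S\ref{sec:count}, and Theorems \ref{thm:char} and \ref{thm:main} in \S\ref{sec:proof}.

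\subsection{Notation}\

We fix a large constant $R$, then take $A$ large in terms of $R$, and let $N\to\infty$. The letter $C$ denotes an absolute constant. The letter $\vep$ denotes a positive quantity which can be made arbitrarily small by taking $R$ large. Both may change from line to line. Implied constants may depend on $R$, $A$ and fixed exponents, but not on any level; all levels are at most $N^2$. We write $\E$ for an expectation or an average over a finite set, and $[\zeta^k]$ for the coefficient of $\zeta^k$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Lattices and Ideals}\label{sec:lat}\

Let $G=\PSL_2(\R)$ and $a_s=\operatorname{diag}(e^{s/2},e^{-s/2})$. We view $\cX$ as the space of unimodular lattices $x$ of row vectors, with geodesic flow $x\mapsto xa_s$. Put $\hgt(x)=\max_{0\ne v\in x}|v|^{-2}$, so that $\cY_A=\{\hgt\le A\}$. Up to sign, $x$ has at most one primitive vector of length less than $1$. For compact $\Omega\subset G$, we have
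\begin{equation}\label{eq:basic}
\inf_s|va_s|^2=2|v_1v_2|,\qquad \#\{g\in\Omega:xg=y\}\ll_\Omega\min(\hgt x,\hgt y).
\end{equation}

For square-free $n$, the space $\cX_n=\Gamma_0(n)\backslash G$ consists of the pairs $(x,x')$ with $x'\subset x$ of index $n$. Let $p\nmid n$ be prime. A point of $\cX_{np}$ above $(x,x')$ is $w=(x,x'\cap x'')$, where $x''$ has index $p$. We set
$$
w^{(p)}:=p^{-1/2}(x'',x'\cap x'')\in\cX_n.
$$
The Hecke operator $T_p\psi(z)$ is the average of $\psi(w^{(p)})$ over the $p+1$ points $w$ above $z$.

For $(u,n)=1$, let $\cX_{n,u}\to\cX_n$ be the cover given by the matrices which are scalar modulo $u$. It is Galois, of degree $i(u)=u^{3+o(1)}$. Let $\Per_\ell(n,u)$ be the set of $(x,x')\in\cX_n$ fixed by $a_\ell$ such that $a_\ell$ acts on $x/ux$ as a scalar. Its preimage in $\cX_{n,u}$ is the fixed set of $a_\ell$. For $\ell>0$ it is a finite union of closed geodesics, and is empty unless
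$$
\ell=\ell_t:=2\log\frac{t+\sqrt{t^2-4}}2\quad\text{with}\quad t\ge3,\quad u^2\mid t^2-4.
$$
The geodesics in $\Per_{\ell_t}(1,u)$ have discriminants $(t^2-4)/e^2$ with $u\mid e$. Their heights are at most $t$, and by the class number formula,
\begin{equation}\label{eq:len}
\operatorname{length}\Per_{\ell_t}(1,u)\ll t^{1+\vep}/u.
\end{equation}

Let $K=N/u^2$. Let $\cT=\cT(N,u)$ be the set of $t\in(N,2N]$ for which $D=(t^2-4)/u^2$ is a discriminant with $\epsilon_D=(t+u\sqrt D)/2$. For $t\in\cT$, Siegel's theorem gives
\begin{equation}\label{eq:siegel}
h_D\gg N^{1-\vep}/u.
\end{equation}
An invertible ideal $\fa$ of $\cO_D$, embedded in $\R^2$ and rescaled, is a point of $\Per_{\ell_t}(1,u)$ on which $a_{\ell_t}$ acts as $\epsilon_D$. Distinct classes give distinct geodesics. Suppose $p\nmid2u$ and $p^2\nmid D$. Then $\cO_D$ has $1+(\frac Dp)$ ideals $\fp$ of norm $p$, all invertible, and the $\fp\fa$ are the sublattices of index $p$ fixed by $a_{\ell_t}$.

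\subsection{Expansion}\

Let $\Gamma'$ be a congruence subgroup. The complement of the constants in $L^2(\Gamma'\backslash G)$ is the sum of a tempered representation and finitely many complementary series $\pi$, with Laplace eigenvalues $\frac14-\nu_\pi^2$. Selberg \cite{Sel65} proved $\nu_\pi\le1/4$. The number of $\pi$ with $\nu_\pi>\nu$ is $\ll q^{1-4\nu+\vep}$ for $\Gamma_0(q)$ by \cite[Theorem 11.7]{Iwa02}, and $\ll q^{3-6\nu+\vep}$ for $\Gamma(q)$ by \cite{Hux86}; see also \cite{Hum18}. Hence on $\cX_{n,u}$,
\begin{equation}\label{eq:density}
\vol(\cX_{n,u})+\sum_\pi N^{2\nu_\pi}\ll N^{1+\vep}\,\fE(n,u),
\end{equation}
where
$$
\fE(n,1):=\frac nN+\frac1{N^{1/2}},\qquad
\fE(n,u):=\frac{(nu)^3}N+\Big(\frac{(nu)^3}N\Big)^{1/2}\quad(u>1).
$$

Fix a smooth probability density $\varphi$ on $G$ with $\varphi(1)>0$, supported in a sufficiently small ball which does not depend on $R$. Put
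$$
f:=\varphi*\delta_{a_R}*\varphi .
$$

\begin{lem}\label{lem:gap}
If $\pi$ is tempered, then $\|\pi(f)\|\le CRe^{-R/2}$. If $\pi$ is a complementary series with $\nu_\pi\le1/4$, then $\|\pi(f)\|\le CRe^{(\nu_\pi-1/2)R}$, and $\pi(f)$ has trace norm at most $C$. On the mean-zero functions on a congruence quotient, or on a product of two, $f$ acts with norm at most $CR^{1/2}e^{-R/4}$.
\end{lem}
\begin{proof}
Composing $\pi(\varphi)$ on either side with the projection to $\mathrm{SO}(2)$-weight $j$ gives norm at most $C(1+|j|)^{-3}$. This bounds the trace norm, and reduces the rest to matrix coefficients of $a_R$ between unit vectors of weights $i,j$. In the tempered case these are bounded by Harish-Chandra's function $\Xi(a_R)\le CRe^{-R/2}$ \cite{CHH88}. For the complementary series, the model on the circle gives the bound $C(1+|i|+|j|)^{\nu_\pi}e^{\nu_\pi R}\Xi(a_R)$. In the last case the representation is almost $L^4$ by Selberg's theorem, so the bound is $\Xi(a_R)^{1/2}$, again by \cite{CHH88}.
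\end{proof}

On an automorphic constituent $\pi$ of the mean-zero part of $L^2(\cX_n)$, the operator $T_p$ acts by $\sqrt p\,\lambda_\pi(p)/(p+1)$. If the Casimir eigenvalue of $\pi$ is at most a fixed power of $N$ in size, then
\begin{equation}\label{eq:RS}
\sum_{p\le2M,\ p\nmid n}|\lambda_\pi(p)|^2\ll MN^\vep\qquad(M\le N).
\end{equation}
For Maass forms this is Iwaniec's Rankin-Selberg bound \cite{Iwa92}; see \cite[\S2]{HM06} for general level. For Eisenstein series, and by Deligne's theorem for holomorphic forms, $|\lambda_\pi(p)|\le2$.

\subsection{Split Primes}

\begin{lem}\label{lem:split}
Let $\cP$ be a set of primes in $(M,2M]$ not dividing $2u$. For fixed $j\ge1$,
$$
\sum_{t\in\cT}\Big|\frac1M\sum_{p\in\cP}\Big(\frac Dp\Big)\Big|^{2j}\ll N^\vep(KM^{-j}+M^{2j}).
$$
\end{lem}
\begin{proof}
We have $(\frac Dp)=(\frac{t^2-4}p)$, whose mean over $t\bmod p$ is $-1/p$. Extend the sum to the $O(N^\vep)$ progressions with $u^2\mid t^2-4$, and open the power. A tuple in which exactly $s$ primes occur once contributes $O(KM^{-s}+M^{2j})$ on each progression. There are $O(M^{j+s/2})$ such tuples, and $0\le s\le 2j$.
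\end{proof}

\section{Construction of the Walk and the Counting Theorem}\label{sec:setup}

\subsection{Construction of the Walk}\

On lines of column vectors use the metric $\dist(\xi,\xi')=|\det(\xi,\xi')|/(|\xi||\xi'|)$, in which $g\in G$ is $\|g\|^2$-Lipschitz. We represent lines by unit vectors. Let $I^+$ and $I^-$ be the closed balls of radius $1/4$ about the basis vectors $e_1$ and $e_2$. Every $b$ in the support of $f$ satisfies
\begin{equation}\label{eq:step}
\|b\|^2\le2e^R,\qquad b^{\pm1}I^\pm\subset I^\pm,\qquad |b^{\pm1}\xi|^2\ge e^R/2\quad(\xi\in I^\pm).
\end{equation}
So $b^{\pm1}$ contracts $I^\pm$ by a factor $2e^{-R}$.

A {\bf path} in a $G$-space is a sequence $x_j=x_{j-1}b_j$, together with its increments $b_j\in\operatorname{supp}f$. Step $j$ joins the vertices $j-1$ and $j$. In a random path, the $b_j$ are independent with density $f$. The nested intervals
$$
J^+_{j,r}:=b_{j+1}\cdots b_{j+r}I^+,\qquad J^-_{j,r}:=b_j^{-1}\cdots b_{j-r+1}^{-1}I^-
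$$
have diameter at most $(2e^{-R})^r$. On a two-sided infinite path they shrink to points $\xi_j^\pm$. Let $g_j\in G$ have first column $\xi_j^+$ and second column along $\xi^-_j$; then $\|g_j\|\le2$. The points $z_j=x_jg_j$ lie on one geodesic:
\begin{equation}\label{eq:shadow}
z_j=z_{j-1}a_{\tau_j},\qquad \tau_j:=2\log|b_j\xi_j^+|\in[R-1,R+1].
\end{equation}

Set
$$
k:=\lfloor 2R^{-1}\log N\rfloor,\qquad\theta:=R^2e^{-R/2}.
$$
Then $e^{kR}\asymp N^2$, $(CR)^k\le N^\vep$, and $\theta^k\ll N^{-1+\vep}$.

Give the $k$-periodic paths in $\Gamma'\backslash G$ the measure $\fm$ with density $\prod_{j=1}^kf(b_j)$ with respect to Haar measure in $x_1,\dots,x_k$. It is invariant under shifting the index. For such a path, $z_0$ is fixed by $a_\ell$, where $\ell=\tau_1+\dots+\tau_k$. Lift the path to $G$, so that $x_k=\g x_0$ with $\g\in\Gamma'$ hyperbolic, and unfold over conjugacy classes as in the trace formula. For $\Psi$ constant along geodesics, this gives
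\begin{equation}\label{eq:unfold}
\int\Psi(z_0,\ell)\,d\fm=\sum_{\ell>0}\cW(\ell)\int_{za_\ell=z}\Psi(z,\ell)\,dz,
\qquad\cW(\ell):=\int_{\{a_s\}\backslash G}f^{*k}(g^{-1}a_\ell g)\,dg,
\end{equation}
where $dz$ is arc length.

\begin{lem}\label{lem:W}
The weight $\cW$ is supported on $|\ell-kR|\le k$, and $\cW\ll N^{-2+\vep}$. For $N<t\le2N$ we have $\cW(\ell_t)\gg N^{-2-\vep}$.
\end{lem}
\begin{proof}
A fixed small ball about $1$ meets its conjugate by $a_R$ in volume comparable to $e^{-R}$. Hence $f\le Ce^{-R}$ everywhere, and $f(ga_Rg')\ge e^{-R}/C$ for $g,g'$ within $1/C$ of the identity. Now $\cW(\ell)$ is the integral of $\prod f(x_{j-1}^{-1}x_j)$ over the paths in $G$ with $x_k=a_\ell x_0$, modulo $\{a_s\}$. By \eqref{eq:shadow}, such a path has $x_j=a_{s_j}g_j^{-1}$ with $|s_j-s_{j-1}-R|\le1$, and we may take $s_0=0$. These paths fill a volume at most $C^k$, which proves the first two claims. For the last, note that $\ell_t/k\to R$, and restrict each $x_j$ to a small ball about $a_{j\ell_t/k}$.
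\end{proof}

\subsection{Statement of the Counting Theorem}\

A {\bf system} is a congruence quotient $Z$ of $G$, or a product of two, together with between one and four $G$-equivariant maps $\sigma_\iota:Z\to\cX$. We again write $\mu$ for its Haar probability measure, and define
$$
\Lambda(s):=\mu\{z:\sigma_\iota(z)a_r\in\cY_A\text{ for all $\iota$ and }0\le r\le s\},\qquad
\gk(Z):=-\limsup_{s\to\infty}\frac{\log\Lambda(s)}s.
$$
Let $\bo_Z(z)$ indicate that the whole geodesics of all $\sigma_\iota(z)$ lie in $\cY_A$.

A system $Z$ on $\cX_m$ with at most two maps gives three others. The system $Z[p]$ lives on $\cX_{mp}$ and has the maps $\sigma_\iota(w^{(p)})$. The system $Z[p,p']$ lives on $\cX_{mpp'}$ and has the maps of both $Z[p]$ and $Z[p']$. The system $Z\times Z$ has the maps of both factors. Clearly
\begin{equation}\label{eq:kappas}
\gk(Z[p])=\gk(Z),\qquad\gk(Z\times Z)=2\gk(Z).
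\end{equation}
Finally, for a system $Z$ on $\cX_n$, put
$$
\cS_{n,u}(\Psi):=i(u)\sum_{\ell>0}\cW(\ell)\int_{\Per_\ell(n,u)}\Psi(z,\ell)\,dz,\qquad
\cN_u(Z,\gk):=\cS_{n,u}(e^{\gk\ell}\bo_Z).
$$
Thus $\cS_{n,u}$ is the sum \eqref{eq:unfold} for $\cX_{n,u}$.

\begin{thm}\label{thm:count}
Let $R$ be large, and $A$ large in terms of $R$. Then $\gk(Z)\le e^{-3R}$ for every system. Let $Z$ be a system on $\cX_m$ with at most two maps, and let $(u,m)=1$. Then
\begin{equation}\label{eq:count1}
\cS_{m,u}(1)=1+O(N^\vep\fE(m,u)),\qquad\cN_u(Z,\gk(Z))=1+O(N^\vep\fE(m,u)).
\end{equation}
There are also numbers $\Delta_p=\Delta_p(Z,N)\ge0$, for primes $p\nmid m$, satisfying
\begin{equation}\label{eq:Delta}
\sum_{M<p\le2M}\Delta_p^2\ll N^\vep\qquad(M\le N),
\end{equation}
such that for distinct primes $p,p'\nmid mu$,
\begin{equation}\label{eq:count2}
\cN_u(Z[p,p'],2\gk(Z))=1+O\big(N^\vep(\Delta_p\Delta_{p'}+\fE(mpp',u))\big).
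\end{equation}
\end{thm}

\subsection{The Decomposition}\

Fix a system $Z$ and a number $0\le\gk\le e^{-3R}$, and assume $A\ge e^{2R^2}$. We express both $\bo_Z$ and $e^{\gk\ell}$ through finite stretches of a path.

An {\bf alarm} at the vertex $j$ is a primitive vector $v$ in some $\sigma_\iota(x_j)$ with $|v|^2\le e^R/A$. Put
$$
\Theta(v;\xi^+,\xi^-):=\frac{|v\xi^+|\,|v\xi^-|}{|\det(\xi^+,\xi^-)|}.
$$
Then $\Theta(v;\xi_j^+,\xi_j^-)$ is the absolute value of the product of the coordinates of $vg_j$. We call the alarm {\bf fatal} if this number is less than $1/(2A)$.

\begin{lem}\label{lem:fatal}
If $\sigma_\iota(z_j)a_s\notin\cY_A$ for some $\iota$ and $|s|\le(R+1)/2$, then there is a fatal alarm at $j$. Conversely, if there is one, then $\sigma_\iota(z_j)a_s\notin\cY_A$ for some $\iota$ and $|s|\le R+3$.
\end{lem}
\begin{proof}
If $|vg_ja_s|^2<1/A$ with $|s|\le(R+1)/2$, then $|v|^2\le4e^{|s|}/A\le e^R/A$, and $v$ is fatal by \eqref{eq:basic}. Conversely, let $v$ be fatal, and flow so as to shrink the larger coordinate of $vg_j$. Within time $R+3$, either the coordinates become equal in size, or the squared length drops to at most $8e^{-3}/A$. In both cases it falls below $1/A$.
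\end{proof}

Let $r(v)\in[1,\infty]$ be the least integer $r\ge1$ such that $\Theta(v;\cdot,\cdot)$ omits the value $1/(2A)$ on $J^+_{j,r}\times J^-_{j,r}$. This box is connected. So the part of the path on the {\bf full interval} $[j-r(v),j+r(v)]$ determines both $r(v)$ and whether $v$ is fatal. The intervals $[j-r,j+r]$ with $1\le r\le r(v)$ are called {\bf active}.

For the weight, put $W_j(0)=1$ and $W_j(d)=\min_{\xi\in J^+_{j,d}}|b_j\xi|^{2\gk}$ for $d\ge1$. Let $w_j(0)=1$ and $w_j(d)=W_j(d)-W_j(d-1)$. By \eqref{eq:step}, $\log|b_j\xi|$ is $C$-Lipschitz on $I^+$. Hence
\begin{equation}\label{eq:marks}
e^{\gk\tau_j}=\sum_{d\ge0}w_j(d),\qquad0\le w_j(d)\le(e^{-R/2}/2)^{d+1}\quad(d\ge1).
\end{equation}
A {\bf marked path} carries integers $d_j\ge0$ on its steps, and has weight $\prod w_j(d_j)$. If $d_j\ge1$, its {\bf mark interval} is $[j-1,j+d_j]$, which consists of the $d_j+1$ steps on which $w_j(d_j)$ depends. On a finite path $x_0,\dots,x_L$ we allow only mark intervals inside $[0,L]$, and count only the active intervals inside $[0,L]$.

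A vertex is a {\bf cut} if it is interior to no active interval and no mark interval. A finite path is {\bf complete} if every alarm has its full interval inside $[0,L]$ and is not fatal. A {\bf block} is a complete marked path with no cuts except $0$ and $L$.

To a set $\cK$ of marked paths of length $L$, attach the operator on $L^2(Z,\mu)$ which sends $\psi$ to
$$
x_0\longmapsto\E_b\sum_{d_1,\dots,d_L}\bo_\cK\prod_jw_j(d_j)\ \psi(x_L).
$$
Unmarked paths are those with all $d_j=0$. Let $P$ be the operator of all paths of length one. Let $U_L$, $B_L$ and $\widetilde B_L$ be the operators of the complete marked paths, of the blocks, and of all marked paths without interior cuts. Then $B_1=\bo_*P\bo_*$, where $\bo_*$ indicates the absence of alarms. A complete marked path splits uniquely into blocks at its cuts, and any concatenation of blocks is complete. So with $U_0=I$,
\begin{equation}\label{eq:renew}
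\sum_{L\ge0}U_L\zeta^L=\Big(I-\sum_{L\ge1}B_L\zeta^L\Big)^{-1}.
\end{equation}
Put $\alpha_L=\langle U_L1,1\rangle\in[0,2^L]$. The main term of $\cN_u(Z,\gk)$ will be
\begin{equation}\label{eq:M}
\cM(Z,\gk):=k\,[\zeta^k]\log\Big(1+\zeta\sum_{L\ge0}\alpha_L\zeta^L\Big).
\end{equation}
Expanding the logarithm shows the following stability property:
\begin{equation}\label{eq:Lip}
\text{if each $\alpha_L$, $L<k$, moves by at most $2^L\delta$, then $\cM$ moves by $O(N^\vep\delta)$.}
\end{equation}

\subsection{Bounds for the Blocks}\

Step $i$ is a {\bf cusp step} if some $\sigma_\iota(x_{i-1})$ has a primitive vector $v$ with $|v|<1$ and $|vb_i|<1$. A step of a finite path is {\bf guarded} if it is a cusp step, or lies in an active interval of radius greater than $R$. Since $A\ge e^{2R^2}$, the steps within distance $R$ of an alarm are cusp steps. So every step in an active interval is guarded.

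\begin{prop}\label{prop:schur}
Let $\cJ\subset\{1,\dots,L\}$, and let $\cK$ be the set of unmarked paths of length $L$ on which every step in $\cJ$ is guarded. The operator of $\cK$ has norm at most $(CR)^Le^{-R|\cJ|/2}$.

If $Z=\Gamma'\backslash G$ and $L=k$, then the periodic paths with $(x_0,\dots,x_k)\in\cK$ and $\hgt\sigma_1(x_0)\le4A$ have $\fm$-measure $\ll\vol(Z)(CR)^ke^{-R|\cJ|/2}$.
\end{prop}

\begin{proof}
We will cover $\cK$ by $(CR)^L$ sets of the following kind. Each has fixed numbers $s_i^\pm=O(R)$ with
\begin{equation}\label{eq:cost}
\sum_{i=1}^L(s_i^++s_i^-)\ge R|\cJ|-12L.
\end{equation}
It also has a line $y_i^+$ depending only on $x_0,b_1,\dots,b_{i-1}$, and a line $y_i^-$ depending only on $x_L,b_{i+1},\dots,b_L$, such that on this set
\begin{equation}\label{eq:target}
\dist(b_ie_1,y_i^+)\le Ce^{-s_i^+},\qquad\dist(b_i^{-1}e_2,y_i^-)\le Ce^{-s_i^-}.
\end{equation}

Suppose this is done. Since $\varphi$ is bounded, $be_1$ and $b^{-1}e_2$ have densities at most $C$ on the projective line. Reveal the increments from left to right. Given $x_0$, the set then has probability at most $C^Le^{-\sum s_i^+}$. From right to left, given $x_L$, it has probability at most $C^Le^{-\sum s_i^-}$. The Schur test bounds the operator norm by the geometric mean of these two numbers, and \eqref{eq:cost} gives the first claim.

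For periodic paths, integrate over $x_0,b_1,\dots,b_{k-1}$. By \eqref{eq:basic} there are $O(1)$ choices of $b_k$, so the measure is $\ll\vol(Z)C^ke^{-\sum s_i^+}$. The same holds with $s_i^-$, and the geometric mean gives the second claim.

It remains to construct the sets. Note that \eqref{eq:target} is vacuous when $s_i^\pm=0$.

\emph{Cusp steps.} Given $\iota$, the vector $\pm v$ is determined by $x_{i-1}$, and $\pm vb_i$ is determined by $x_i$. Take $y_i^+=\ker v$ and $y_i^-=\ker(vb_i)$. By \eqref{eq:step},
$$
\dist(b_ie_1,y_i^+)=\frac{|vb_ie_1|}{|v||b_ie_1|}\le\frac{2|vb_i|}{e^{R/2}|v|},\qquad
\dist(b_i^{-1}e_2,y_i^-)\le\frac{2|v|}{e^{R/2}|vb_i|}.
$$
So \eqref{eq:target} holds with $s_i^+=\lfloor R/2-\log(|vb_i|/|v|)\rfloor$ and $s_i^-=R-s_i^+$. There are at most $CR$ values of $(\iota,s_i^+)$.

\emph{Long intervals.} Let $[j-r,j+r]$ be active for the alarm $v$, with $r>R$. Then $\Theta(v;\xi^+,\xi^-)=1/(2A)$ for some $\xi^\pm\in J^\pm_{j,r-1}$. Let $v^\perp={}^t(v_2,-v_1)$, so that $\det(v^\perp,\xi)=v\xi$. Writing the line $\xi^+$ as $\xi^-+\lambda v^\perp$, we find $\lambda=\pm2Av\xi^-$. Thus
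$$
\xi^+=h\xi^-\text{ as lines},\qquad h:=I\pm2Av^\perp v\in G,\qquad\|h\|\le3e^R.
$$
Given $\iota$ and the sign, $h$ is determined by $x_j$. The line $y=hb_j^{-1}\cdots b_{j-r+2}^{-1}e_2$ depends only on the path up to $j$, and
$$
\dist(y,\xi^+)\le9e^{2R}(2e^{-R})^{r-1}.
$$
For $1\le i\le r-5r/R$, put $g=(b_{j+1}\cdots b_{j+i-1})^{-1}$ and $y^+_{j+i}=gy$. Then
$$
\dist(y^+_{j+i},g\xi^+)\le4^re^{R(i-r+2)}\le e^{-R},
$$
because $R(r-i-3)\ge2r$. Also $g\xi^+$ lies in $b_{j+i}I^+$, hence within $2e^{-R}$ of $b_{j+i}e_1$. So step $j+i$ satisfies \eqref{eq:target} with $(s^+,s^-)=(R,0)$. Reversing time and using $h^{-1}$, step $j+1-i$ satisfies it with $(s^+,s^-)=(0,R)$. At most $12r/R$ steps of the interval are left out.

Given a path in $\cK$, choose a minimal family of long active intervals covering the non-cusp steps in $\cJ$. No step lies in three of them, so their radii sum to at most $L$. Hence at most $12L/R$ steps of $\cJ$ are left out, which gives \eqref{eq:cost}. The family is determined by its sets of left and right endpoints. Together with the indices $\iota$, the signs, and the choice made at each step, this leaves $(CR)^L$ possibilities.
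\end{proof}

If $L\ge2$ and there is no interior cut, then every step outside the mark intervals is guarded. By \eqref{eq:marks}, marks whose intervals cover $l$ steps have weight at most $e^{-Rl/2}\prod2^{-d_j}$. Apply Proposition \ref{prop:schur} and sum over the marks. Also $P-B_1$ involves only cusp steps. For large $R$ we obtain
\begin{equation}\label{eq:blocks}
\|B_L\|\le\|\widetilde B_L\|\le\theta^L\quad(L\ge2),\qquad\|B_1-P\|\le\theta.
\end{equation}

\section{Main Term Analysis}\label{sec:main}

\begin{prop}\label{prop:main}
As $A\to\infty$, we have $\gk(Z)\to0$ uniformly over all systems. If $\gk(Z)\le e^{-3R}$, then
$$
\cM(Z,\gk(Z))=1+O(N^{-1/2+\vep}).
$$
\end{prop}

\begin{proof}
For now let $\gk\in[0,e^{-3R}]$ be arbitrary. Let $\Pi$ be the orthogonal projection onto the constants, and put
$$
E_1:=B_1-\Pi,\qquad E_L:=B_L\quad(L\ge2).
$$
By Lemma \ref{lem:gap} and \eqref{eq:blocks}, $\|E_L\|\le\theta^{L/2}$. On the disc $|\zeta|\le\varrho:=\theta^{-1/2}/10$, define
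$$
Y(\zeta):=\Big(I-\sum_LE_L\zeta^L\Big)^{-1},\qquad\omega(\zeta):=\langle Y(\zeta)1,1\rangle.
$$
Then $|\omega-1|\le1/8$ there. Since $\Pi$ has rank one, \eqref{eq:renew} gives
\begin{equation}\label{eq:resolvent}
\sum_LU_L\zeta^L=Y+\frac{\zeta\,Y\Pi Y}{1-\zeta\omega},\qquad
1+\zeta\sum_L\alpha_L\zeta^L=\frac1{1-\zeta\omega}.
\end{equation}
By Rouch\'e's theorem, $1-\zeta\omega$ has exactly one zero $\zeta_0$ in the disc. It is real, and lies in $[8/9,8/7]$. So
\begin{equation}\label{eq:growth}
\limsup\|U_L\|^{1/L}=\limsup\alpha_L^{1/L}=1/\zeta_0.
\end{equation}
The quotient $(1-\zeta\omega)/(1-\zeta/\zeta_0)$ is within $1/2$ of $1$ on $|\zeta|=\varrho$, and hence on the disc. Cauchy's estimate for its logarithm gives
\begin{equation}\label{eq:Mz0}
\cM(Z,\gk)=\zeta_0^{-k}+O(k\varrho^{-k})=\zeta_0^{-k}+O(N^{-1/2+\vep}).
\end{equation}

To identify $\zeta_0$, take a two-sided random path with $x_0$ distributed by $\mu$. Then $z_0$ is also distributed by $\mu$, independently of the increments. Write $s_L=\tau_1+\dots+\tau_L$. The first half of Lemma \ref{lem:fatal} gives
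\begin{equation}\label{eq:upper}
\alpha_L\le\E[\Lambda(s_L)e^{\gk s_L}].
\end{equation}
We claim that conversely
\begin{equation}\label{eq:lower}
\limsup_{L\to\infty}\E[\Lambda(s_L+2R+6)e^{\gk s_L}]^{1/L}\le1/\zeta_0.
\end{equation}
By the second half of the lemma, this expectation is at most that of $e^{\gk s_L}$ on the event that no alarm at $0,\dots,L$ is fatal. By \eqref{eq:marks}, $e^{\gk s_L}$ is at most twice the total weight of the markings of $x_0,\dots,x_L$. Split such a marked path at its cuts. Every piece except the first and the last is a block. Indeed, the largest active interval in $[0,L]$ of an alarm in such a piece reaches neither $0$ nor $L$, and so is the full interval. The expectation is therefore at most
$$
2\|\widetilde B_L\|+2\sum_{i+i'\le L}\|\widetilde B_i\|\,\|U_{L-i-i'}\|\,\|\widetilde B_{i'}\|,
$$
and \eqref{eq:lower} follows from \eqref{eq:blocks} and \eqref{eq:growth}.

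First take $\gk=0$. Then \eqref{eq:growth} and \eqref{eq:upper} give $7/8\le e^{-(R-1)\gk(Z)}$. So $\gk(Z)\le1/R$ whenever $A\ge e^{2R^2}$. As $R$ may be any large number, this proves the first assertion.

Now take $\gk=\gk(Z)$. Then $\Lambda(s)e^{\gk s}\le e^{o(s)}$, so \eqref{eq:upper} gives $\zeta_0\ge1$. On the other hand, $\Lambda(s)e^{\gk s}=e^{o(s)}$ along some sequence $s\to\infty$. By the ergodic theorem, $s_L/L$ tends in probability to a constant $\bar\tau$. Fix a small $\delta>0$ and let $L=\lfloor(1-\delta)s/\bar\tau\rfloor$. With probability at least $1/2$ we have $(1-2\delta)s\le s_L\le s-2R-6$. Since $\Lambda$ is non-increasing, the expectation in \eqref{eq:lower} is at least $e^{-2\delta\gk s-o(s)}$. Letting $\delta\to0$ gives $\zeta_0\le1$. Thus $\zeta_0=1$, and \eqref{eq:Mz0} completes the proof.
\end{proof}

\section{Error Term Analysis}\label{sec:err}

\begin{prop}\label{prop:err}
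For a system $Z$ on $\cX_n$, $(u,n)=1$, and $0\le\gk\le e^{-3R}$,
$$
\cN_u(Z,\gk)=\cM(Z,\gk)+O(N^\vep\fE(n,u)).
$$
\end{prop}

\begin{proof}
Pull the system back to $\cX_{n,u}$, whose volume we call $V$. This does not change the $\alpha_L$. By \eqref{eq:unfold}, Lemma \ref{lem:fatal} and \eqref{eq:marks}, $\cN_u(Z,\gk)$ is the total weight of the $k$-periodic marked paths without fatal alarms. On these, $\hgt\sigma_1(x_j)\le4A$ for all $j$.

First consider the paths on which every step lies in an active interval or a mark interval. We claim that, for some vertex $j$, all but two of the steps of $x_j,\dots,x_{j+k}$ outside the mark intervals are guarded on this finite path. This is clear if some vertex is interior to no active interval. Otherwise, give each alarm its active interval of radius $\min(r(v),k)$. Decrease these radii periodically, one unit at a time, until some vertex $j$ is interior to none of the intervals. The last decrease uncovers at most two steps modulo $k$, which proves the claim.

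There are at most $k^3$ choices for $j$ and the two steps. Apply the second part of Proposition \ref{prop:schur}, and sum over the marks as for \eqref{eq:blocks}. These paths contribute $O(k^3V\theta^k)$, which is acceptable by \eqref{eq:density}.

Every other path has two consecutive cuts, and splits into blocks. The $B_L$ have bounded, compactly supported kernels. So a given set of cuts in $\Z/k\Z$, with gaps $L_1,\dots,L_s$, contributes $\tr(B_{L_1}\cdots B_{L_s})$, where some $L_i=1$.

By \eqref{eq:basic}, convolution with $\varphi$, cut off on one side to $\hgt\sigma_1\le N^2$, has squared Hilbert-Schmidt norm $\ll V\log N$. Hence $B_1=\bo_*P\bo_*$ has trace norm $\ll V\log N$. We now substitute $B_1=\Pi+E_1$ and expand into words in $\Pi$ and the $E_L$.

Group the words containing $\Pi$ by the set of its positions in $\Z/k\Z$. Their traces factor, and $l$ steps between consecutive positions contribute $[\zeta^l]\omega$. By \eqref{eq:resolvent}, these words add up to
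$$
\sum_{s\ge1}\frac ks[\zeta^k](\zeta\omega)^s=k[\zeta^k]\log\frac1{1-\zeta\omega}=\cM(Z,\gk).
$$

At most $2^k$ words remain, and each contains $E_1$. List the complementary series $\pi_1,\dots,\pi_J$ in $L^2(\cX_{n,u})$ with $\nu_1\le\dots\le\nu_J$. Let $P_i$ be $P$ composed with the projection onto $\pi_i$, and put
$$
E^{(i)}:=E_1-\sum_{j>i}P_j\qquad(0\le i\le J).
$$
Then $E^{(0)}$ is the sum of $B_1-P$ and the tempered part of $P$. It has norm at most $2\theta$ and trace norm $\ll V\log N+J$. By Lemma \ref{lem:gap} and orthogonality, $\|E^{(i)}\|\le3\theta e^{\nu_iR}$ for $i\ge1$.

In a given word, put $E^{(0)}$ in place of $E_1$, and then pass from $E^{(i-1)}$ to $E^{(i)}$ for $i=1,\dots,J$. The $i$-th passage changes the word by at most $k$ terms, each with one factor $P_i$ of bounded trace norm. So the trace of the word is
$$
\ll k(3\theta)^{k-1}\Big(V\log N+\sum_ie^{\nu_iRk}\Big)\ll N^\vep\fE(n,u),
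$$
by \eqref{eq:density}.
\end{proof}

\section{Proof of the Counting Theorem}\label{sec:count}

Propositions \ref{prop:main} and \ref{prop:err} give the bound for $\gk(Z)$ and the second estimate in \eqref{eq:count1}.

For the first, let $\sigma_1:\cX_{m,u}\to\cX$ be the natural map. By \S\ref{sec:lat} and Lemma \ref{lem:W}, every $k$-periodic path stays below height $N^2$. Let $\bo_\circ$ indicate this region, and let $B=\bo_\circ P\bo_\circ$. Then $\cS_{m,u}(1)=\tr B^k$. We have $\|B-P\|\le\theta$, because $P-B$ involves only cusp steps. So the trace expansion of \S\ref{sec:err} applies with $B_1=B$ and no longer blocks. Now $\alpha_L=\langle B^L1,1\rangle=1+O(kN^{-2})$ for $L<k$, and \eqref{eq:M} equals $1$ when all $\alpha_L=1$. The estimate follows from \eqref{eq:Lip}.

We turn to \eqref{eq:count2}. For $b=(b_1,\dots,b_L)$, let $\Phi_b(x_0)$ indicate that the path in $Z$ with start $x_0$ and increments $b$ is complete. Put $\Phi_b^0=\Phi_b-\int\Phi_b\,d\mu$, and
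$$
\Delta_p^2:=\sum_{1\le L<k}\E_b\|T_p\Phi_b^0\|^2.
$$
Take the parameter $\gk$ to be $2\gk(Z)$. The total weight $W(b)\le2^L$ of the markings depends only on $b$. Completeness is a condition on each map separately. Over a point of $\cX_m$, the sublattices of index $p$ and $p'$ are independent. Therefore
$$
\alpha_L(Z[p,p'])=\E_b\,W(b)\langle T_p\Phi_b,T_{p'}\Phi_b\rangle,\qquad
\alpha_L(Z\times Z)=\E_b\,W(b)\Big(\int\Phi_b\,d\mu\Big)^2.
$$
These differ by at most $2^L\Delta_p\Delta_{p'}$. By \eqref{eq:Lip}, \eqref{eq:kappas} and Proposition \ref{prop:main} for $Z\times Z$,
$$
\cM(Z[p,p'],2\gk(Z))=1+O\big(N^\vep(\Delta_p\Delta_{p'}+N^{-1/2})\big).
$$
Proposition \ref{prop:err} now gives \eqref{eq:count2}.

To prove \eqref{eq:Delta}, we need a little regularity of $\Phi_b$. Move $x_0$ by an element within $N^{-6}$ of the identity. Since $\|b_1\cdots b_j\|^2\le N^3$, each $x_j$ moves by $O(N^{-3})$. The value of $\Phi_b$ is decided by $O(k^2)$ comparisons, concerning the primitive vectors $v\in\sigma_\iota(x_j)$ with $|v|<1$. We compare $|v|^2$ with $e^R/A$, and we compare the maximum and minimum of $\Theta(v;\cdot,\cdot)$ on $J^+_{j,r}\times J^-_{j,r}$ with $1/(2A)$.

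For fixed $b$, each of these functions of $v$ is homogeneous of degree two and Lipschitz on the unit disc. So it lies within $O(N^{-3})$ of its threshold on a part of the disc of area $O(N^{-3})$. By Siegel's mean value theorem, $\Phi_b$ changes on a set of measure $O(k^2N^{-3})$.

Smoothing at scale $N^{-6}$ thus changes $\Phi_b$ by $O(N^{-1})$ in $L^2$. The Casimir operator sends the smoothed function to one of norm $O(N^{12})$. So the part of $\Phi_b$ with Casimir eigenvalue of size above $N^{13}$ has norm $O(N^{-1})$. Use $\|T_p\|\le1$ on this part, and \eqref{eq:RS} on the rest of $\Phi_b^0$. This gives $\sum_{M<p\le2M}\|T_p\Phi_b^0\|^2\ll N^\vep$, and completes the proof of Theorem \ref{thm:count}.\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Recall $\cT=\cT(N,u)$ and $K=N/u^2$ from \S\ref{sec:lat}. Let $Q$ and $M$ be fixed positive powers of $N$ with
$$
2Q\le M\le K^{1/3},\qquad\text{and put}\qquad\fV:=\frac1M+\fE(Q^2M^2,u).
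$$
Let $\cP$ and $\cQ$ be the sets of primes not dividing $u$ in $(M,2M]$ and $(Q,2Q]$. For $t\in\cT$, let $F=e^{\gk_A\ell_t}\bo_{\sL_A(D)}$, a function on $\sC_D$. Then
$$
0\le F\ll N^\vep,\qquad\cE_A(D)=\max_\chi|\E_\g(F(\g)-1)\chi(\g)|.
$$
Let $Z_1$ be $\cX$ with the identity map. For $m=q_1q_2$ with distinct $q_1,q_2\in\cQ$, let $Z_m=Z_1[q_1,q_2]$. Write $\gk^{(m)}=\gk(Z_m)$, so that $\gk^{(1)}=\gk_A$.

\subsection{The Variance}

\begin{prop}\label{prop:var}
We have
\begin{equation}\label{eq:var1}
\sum_{t\in\cT}|\E_\g F(\g)-1|^2\ll N^\vep K\fV.
\end{equation}
For $m=q_1q_2$ as above, with $\fq_i$ ranging over the split ideals of norm $q_i$,
\begin{equation}\label{eq:var2}
\sum_{t\in\cT}\sum_{\fq_1,\fq_2}\big|\E_\g F(\fq_1\g)F(\fq_2\g)-e^{(2\gk_A-\gk^{(m)})\ell_t}\big|^2\ll N^\vep K\fV.
\end{equation}
Here, with $\Delta_q=\Delta_q(Z_1,N)$,
\begin{equation}\label{eq:rates}
e^{(2\gk_A-\gk^{(m)})\ell_t}=1+O\big(N^\vep(\Delta_{q_1}\Delta_{q_2}+Q^{-1})\big).
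\end{equation}
\end{prop}

\begin{proof}
Let $m=1$ or $m=q_1q_2$. For $z\in\Per_\ell(m,u)$, define the amplifier
$$
\cA(z,\ell):=\frac{e^{\gk^{(m)}\ell}}{|\cP|}\sum_{p\in\cP}\sum_w\bo_{Z_m}(w^{(p)}),
$$
where $w$ runs over the points of $\cX_{mp}$ above $z$ which are fixed by $a_\ell$. We claim that
\begin{equation}\label{eq:amp}
\cS_{m,u}\big((\cA-1)^2\big)\ll N^\vep\fV.
\end{equation}
Open the square. The constant term is $\cS_{m,u}(1)$. The sum $\cS_{m,u}(\cA)$ is the average of $\cN_u(Z_m[p],\gk^{(m)})$. The terms $p\ne p'$ of $\cS_{m,u}(\cA^2)$ add up to
$$
|\cP|^{-2}\sum_{p\ne p'}\cN_u(Z_m[p,p'],2\gk^{(m)}).
$$
By Theorem \ref{thm:count} and \eqref{eq:kappas}, all three are $1+O(N^\vep\fV)$.

For the terms $p=p'$, note that $a_\ell$ fixes at most two sublattices of a given prime index, unless it is scalar modulo that prime. By Lemma \ref{lem:W} and \eqref{eq:len}, these terms contribute
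$$
\ll\frac{N^\vep}{M^2}\sum_{p\in\cP}\sum_{e\mid mp}e^2\cdot\frac{u^3}{N^2}\cdot\frac N{eu}\Big(\frac K{e^2}+1\Big)\ll\frac{N^\vep}M,
$$
since $e\ll M^3\le K$. This proves \eqref{eq:amp}.

The $t\in\cT$ with $p^2\mid D$ for some $p\in\cP$ number $O(N^\vep K/M)$, and we bound their terms in \eqref{eq:var1} and \eqref{eq:var2} trivially. For the other $t$, when $m=q_1q_2$, keep in \eqref{eq:amp} only the geodesics through the points $(\fa,\fq_1\fq_2\fa)$, with $\fa$ running over representatives of $\sC_D$. By \S\ref{sec:lat}, $\cA$ takes there the value
$$
\frac{e^{(\gk^{(m)}-2\gk_A)\ell_t}}{|\cP|}\sum_{\fp}F(\fq_1\fp\fa)F(\fq_2\fp\fa),
$$
where $\fp$ has norm in $\cP$. Since $\fp$ permutes the classes, the average over $\fa$ is
$$
\vartheta(t)\,e^{(\gk^{(m)}-2\gk_A)\ell_t}\,\E_\g F(\fq_1\g)F(\fq_2\g),\qquad
\vartheta(t):=1+\frac1{|\cP|}\sum_{p\in\cP}\Big(\frac Dp\Big).
$$
These $h_D$ geodesics have equal weights in $\cS_{m,u}$. Their total weight is at least $i(u)\cW(\ell_t)h_D\gg N^{-\vep}/K$, by Lemma \ref{lem:W} and \eqref{eq:siegel}. So \eqref{eq:amp} and Cauchy-Schwarz give \eqref{eq:var2} with an extra factor $\vartheta(t)$ on the average. It can be removed, because Lemma \ref{lem:split} gives $\sum_t(\vartheta(t)-1)^2\ll N^\vep K/M$. For $m=1$, the average of $\cA$ over the points $\fa$ is $\vartheta(t)\E_\g F(\g)$, and the same argument gives \eqref{eq:var1}.

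Finally, let $\delta$ be the error term in \eqref{eq:rates}. We may assume that $\delta$ is small, since the left side is $O(N^\vep)$. We have $\fE(m,1)\ll1/Q$. So by Theorem \ref{thm:count}, both $\cN_1(Z_m,2\gk_A)$ and $\cN_1(Z_m,\gk^{(m)})$ are $1+O(\delta)$. Their terms are non-negative, so their ratio equals $e^{(2\gk_A-\gk^{(m)})\ell}$ for some $\ell\asymp\log N$. This gives \eqref{eq:rates}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:char}}

\begin{prop}\label{prop:fourier}
For all but $O(N^\vep KQ^2\fV)$ of the $t\in\cT$, we have $\cE_A(D)\ll N^\vep Q^{-1/2}$.
\end{prop}

\begin{proof}
Only $O(1)$ primes of $\cQ$ divide a given $D$. Apply Lemma \ref{lem:split} to $\cQ$, with $j$ chosen so that $M\le Q^j<MQ$. Outside $O(N^\vep KQ^2/M)$ values of $t$, at least $|\cQ|/4$ primes of $\cQ$ split.

Next add the summand of \eqref{eq:var1} to the average over $q_1\ne q_2$ of the inner sum in \eqref{eq:var2}. Outside $O(N^\vep KQ^2\fV)$ values of $t$, the result is at most $Q^{-2}$.

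For a remaining $t$, let $\fq$ range over the split ideals with norm in $\cQ$. For any character $\chi$, translation by $\fq$ and Cauchy-Schwarz give
\begin{align*}
|\E_\g(F(\g)-1)\chi(\g)|^2&\le\E_\g\big|\E_\fq\,\chi(\fq)(F(\fq\g)-1)\big|^2\\
&\le\E_{\fq_1,\fq_2}\big|\E_\g F(\fq_1\g)F(\fq_2\g)-1\big|+2|\E_\g F(\g)-1|.
\end{align*}
The right side does not depend on $\chi$. Pairs of equal norm contribute $O(N^\vep/Q)$. The rest is also $O(N^\vep/Q)$, by the choice of $t$, \eqref{eq:rates} and \eqref{eq:Delta}.
\end{proof}

Choose $R$ so large that every $\vep$ is small compared to $\eta$.

For \eqref{eq:char1}, we may assume that the exponent of $T$ is below $1/2$. Take
$$
u=1,\qquad Q=N^{4\beta+\eta/2}\le N^{1/8},\qquad M=(N/Q^2)^{1/3}.
$$
Then $\cT$ contains every integer in $(N,2N]$, and $\fV\ll1/M$. For large $N$, Proposition \ref{prop:fourier} gives $\cE_A(D)\le D^{-\beta}$ with
$$
\ll N^{2/3+\vep}Q^{8/3}=N^{2/3+32\beta/3+4\eta/3+\vep}
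$$
exceptions. Summing over dyadic $N\ll T^{1/2}$ proves \eqref{eq:char1}.

For \eqref{eq:char2}, write $\epsilon_D=(t+u\sqrt D)/2$ with $N<t\le2N$. The hypothesis gives $\sqrt D\ge\epsilon_D^{2/3+8\eta/9}$, so $u\le N^{1/3-\eta/2}$ for large $N$. Take $M=N^{\eta/8}$ and $Q=N^{\eta/32}$. Then $\fE(Q^2M^2,u)\ll N^{-9\eta/32}$, so again $\fV\ll1/M$. We get $\cE_A(D)\le D^{-\eta/200}$ with $O(KN^{-\eta/20})$ exceptions. Since $D\le T$ forces $N/u\ll T^{1/2}$, this is $O(T^{1/2-\eta/40}/u)$. Summing over $u$ and dyadic $N$ proves \eqref{eq:char2}.\qed

\subsection{Proof of Theorem \ref{thm:main}}\

We may assume $\eta\le1/10$. Put $\beta=\eta/400$ and $c=\beta/2$. Apply Theorem \ref{thm:char} with $\eta/2$, taking $A$ so large that also $\gk_A<\beta/10$. Let $\sD$ consist of the sufficiently large fundamental $D$ with
$$
\epsilon_D\le D^{3/4},\qquad\cE_A(D)\le D^{-\beta}.
$$
The two bounds for exceptional sets in part (2) follow at once.

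Let $D\in\sD$. Write $\rho=\epsilon_D^{-2\gk_A}\ge D^{-\beta/5}$ and $\widehat F(\chi)=\E_\g F(\g)\chi(\g)$. If $H$ has index at most $D^c$, then
$$
|\g H\cap\sL_A(D)|=\rho|H|\sum_{\chi|_H=1}\widehat F(\chi)\overline{\chi(\g)}=\rho|H|\big(1+O(D^{-\beta/2})\big).
$$
This exceeds $|H|^{1-\eta}$, because $|H|\ge D^{1/3}$ by Siegel's theorem. The number of ways to write $\g$ as a product of three low-lying classes is
$$
\rho^3h_D^2\sum_\chi\widehat F(\chi)^3\overline{\chi(\g)}.
$$
The trivial character contributes $1+o(1)$ to the sum. By Parseval, the others contribute at most $D^{-\beta}\E_\g F(\g)^2\le2D^{-\beta}/\rho=o(1)$. This proves part (1).

It remains to prove \eqref{eq:log2}. Take coprime odd $u_1,u_2\le T^{1/100}$, and put $u=u_1u_2$. Consider the odd $t$ with
$$
\tfrac12u\sqrt T<t\le u\sqrt T,\qquad u_1^2\mid t-2,\qquad u_2^2\mid t+2.
$$
They form a progression of length $\sqrt T/(4u)+O(1)$. The odd numbers $(t-2)/u_1^2$ and $(t+2)/u_2^2$ are coprime. Each is divisible by $p^2$ on at most one class modulo $p^2$ of the index of the progression, and only primes $p\ll T^{0.26}$ matter. Since $2\sum_{p\ge3}p^{-2}<1/2$, the number $D=(t^2-4)/u^2$ is square-free for at least half of these $t$.

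Such a $D$ is $1$ modulo $4$, hence fundamental, and $D\le T$. We have $t<D^{0.6}$, while $\epsilon_D^2>D$. So $\epsilon_D=(t+u\sqrt D)/2\le D^{3/4-\eta}$, and $D$ determines $t$, $u_1$ and $u_2$. Summing $\sqrt T/(u_1u_2)$ gives $\gg T^{1/2}(\log T)^2$ such discriminants. All but $O(T^{1/2-c})$ of them lie in $\sD$, which completes the proof.\qed

\end{document}
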